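\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\mc}{\mathcal}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\TL}{\mathrm{TL}}
\newcommand{\Mor}{\mathrm{Mor}}
\newcommand{\Gaut}{\G_{\mathrm{aut}}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Quantum automorphism groups]{Factoriality, simplicity and selflessness for all non-co-amenable quantum automorphism groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\G$ be the quantum automorphism group of a finite dimensional C$^\ast$-algebra with an arbitrary faithful state. We prove that if $\G$ is not co-amenable, then $L^\infty(\G)$ is a full factor and $C_r(\G)$ is simple and selfless. For a $\delta$-form on $B$ this covers the whole range $\dim B\ge5$, and in particular the quantum permutation groups $S_5^+$, $S_6^+$ and $S_7^+$. It follows that $C_r(\G)$ has a unique trace, stable rank one and strict comparison when the Haar state is tracial, and is purely infinite otherwise. The same results hold for every free orthogonal quantum group $O_F^+$ with $F$ of size at least $3$.
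\end{abstract}
\maketitle

\section{Introduction}

A finite dimensional C$^\ast$-algebra $B$ with a faithful state $\psi$ has a universal compact quantum group of symmetries, Wang's \textit{quantum automorphism group} $\G=\Gaut(B,\psi)$ \cite{Wa98}. The uniform measure on $n$ points gives the quantum permutation group $S_n^+$. Banica \cite{Ba99,Ba02} determined the representation theory of $\G$ when $\psi$ is a \textit{$\delta$-form}, and showed that $\G$ is then co-amenable exactly when $\dim B\le4$. The general case reduces to this one by taking free products \cite{DeFrYa}.

Each $B$ carries a unique tracial $\delta$-form. For this state it was conjectured that $L^\infty(\G)$ is a full, prime II$_1$-factor and that $C_r(\G)$ is simple with unique trace as soon as $\dim B\ge5$ (see the introductions of \cite{BaCo,Br}). Brannan \cite{Br} proved this for $\dim B\ge8$. His proof adapts work of Vaes and Vergnioux \cite{VaVe} on the free orthogonal quantum groups $O_F^+$. They obtained factoriality and fullness when $\|F\|^2\le\Tr(F^*F)/\sqrt5$, and simplicity when $\|F\|^8\le\frac38\Tr(F^*F)$. In both papers one part of a commutator operator has to dominate the others in norm, and this is the source of the numerical restrictions. Later work has established approximation properties for all parameters \cite{DeFrYa}, compared the tracial quantum automorphism groups of algebras of equal dimension \cite{BEHY}, and developed boundary methods for uniqueness of traces and simplicity \cite{KKSV,AnVe}. As far as we know, the restrictions above have remained in place.

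In this paper we remove them. For every $\delta$-form with $\dim B\ge5$, tracial or not, and for every $O_F^+$ with $F$ of size at least $3$, we show that $L^\infty(\G)$ is a full factor and determine its type (Theorem \ref{thm:factor}), and we show that $C_r(\G)$ is simple (Theorem \ref{thm:simple}). This proves the conjecture, including the six cases left open in \cite{Br}. We then drop the assumption that $\psi$ is a $\delta$-form: for a non-trivial quantum automorphism group, factoriality, fullness and simplicity are each \textit{equivalent} to the failure of co-amenability (Theorem \ref{thm:all}).

In all of these cases we prove more, namely that $C_r(\G)$ is \textit{selfless} in the sense of Robert \cite{Ro}. So it has stable rank one and strict comparison in the Kac case, and it is purely infinite otherwise (Corollary \ref{cor:regular}). This appears to be new for $S_n^+$ and $O_n^+$ even when $n$ is large. Selflessness of the reduced C$^\ast$-algebras of finitely generated free groups is due to Amrutam, Gao, Kunnawalkam Elayavalli and Patchell \cite{AGKP}. The closest analogues of our results are those of Klisse and Pagliero \cite{KlPa} for $q$-Gaussian algebras and of Kumar, Lu and Wang \cite{KuLuWa} for $q$-Araki--Woods algebras.

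Everything rests on one construction (Theorem \ref{thm:creation}). We find operators $T$ on $L^2(\G)$ such that $T^*aT\approx h(a)1$ in norm, where $h$ is the Haar state, and such that $T+T^*$ is an element of $C_r(\G)$ fixed by the modular group. The use of such operators to prove selflessness is due to Ozawa \cite{Oz}, building on a splitting of Haagerup and Pisier \cite{HaPi}. Our $T$ is a sum of ``creation parts'' of matrix coefficients of large irreducible representations. A coefficient depends on two vectors, and we choose them for different purposes. One makes long cancellations improbable and is orthogonal to its own shifts. The other looks like a categorical trace near each of its two ends. The estimates we need on Jones--Wenzl projections come from \cite{VaVe}. We do not use the property of rapid decay, which fails outside the Kac case.

Section \ref{sec:prelim} sets up notation. Section \ref{sec:QAG} describes the representation theory and gives the basic estimates. The operators $T$ are constructed in Section \ref{sec:creation}, and the structural results are deduced in Section \ref{sec:structure}. Section \ref{sec:appendix} is an appendix proving Lemma \ref{lem:words}, an elementary construction of tensors which accounts for the threshold $\dim B\ge5$.

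\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Inner products are linear in the second variable, $\omega_{\eta,\xi}=\langle\eta|\,\cdot\,\xi\rangle$, and $0\in\N$. For $0<q<1$ we put $[a]_q=(q^a-q^{-a})/(q-q^{-1})$. All free products of C$^\ast$-algebras are reduced, and $A^{\mc U}$ denotes a norm ultrapower of $A$.

\subsection{Compact Quantum Groups}
We refer to \cite{NeTu} for the facts in this subsection. Let $\G$ be a compact quantum group with Haar state $h$. We regard its Hopf $\ast$-algebra $\mc A$ as a subalgebra of $C_r(\G)\subset L^\infty(\G)\subset\mc B(L^2(\G))$, and write $\Omega$ for the cyclic vector and $J$ for the modular conjugation. The elements of $\mc A$ fixed by the modular group of $h$ form a $\ast$-subalgebra $\mc A_0$.

Let $U$ be a self-conjugate irreducible unitary representation on $H$. An isometry $t\in\Mor(1,U\boxtimes U)$ has the form
\begin{equation}\label{eq:t}
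t=m^{-1/2}\sum_iQ^{1/2}e_i\otimes e_i^\#.
\end{equation}
Here $(e_i)$ is an orthonormal basis, $Q>0$, $m=\Tr\,Q=\Tr\,Q^{-1}$ is the quantum dimension, and $\xi\mapsto\xi^\#$ is an anti-unitary with $(Q\xi)^\#=Q^{-1}\xi^\#$. The first and second marginals of $t$ are the states
\[
\varphi^+=m^{-1}\Tr(Q\,\cdot)\qquad\text{and}\qquad\varphi^-=m^{-1}\Tr(Q^{-1}\,\cdot).
\]
Thus $\id\otimes\varphi^+$ and $\varphi^-\otimes\id$ are the normalized categorical partial traces, and they send intertwiners to intertwiners.

We normalize matrix coefficients by putting
\[
W(\eta,\xi)=m^{1/2}(\omega_{Q^{1/2}\eta,\xi}\otimes\id)U\qquad(\eta,\xi\in H).
\]
By the orthogonality relations, $W(\eta,\xi)\Omega\mapsto\overline\eta\otimes\xi$ identifies the corresponding subspace of $L^2(\G)$ unitarily with $\overline H\otimes H$. Call $\xi$ \textit{neutral} if $Q\xi=\xi$. If $\eta$ and $\xi$ are neutral, then
\begin{equation}\label{eq:adjoint}
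W(\eta,\xi)\in\mc A_0\qquad\text{and}\qquad W(\eta,\xi)^*=W(\eta^\#,\xi^\#).
\end{equation}

\subsection{Selflessness}
Let $A\ne\C$ be a unital C$^\ast$-algebra with a faithful state $\rho$. By \cite[Theorem 2.6]{Ro}, $(A,\rho)$ is \textit{selfless} if and only if, for some unital C$^\ast$-algebra $A'\ne\C$ with a faithful state $\rho'$, there is a state-preserving embedding $(A,\rho)*(A',\rho')\to(A^{\mc U},\rho^{\mc U})$ extending the diagonal embedding of $A$. In that case $A$ is simple. Moreover, $A$ has stable rank one and strict comparison with respect to $\rho$ if $\rho$ is a trace, and $A$ is purely infinite if it is not \cite[Theorem 3.1]{Ro}.

\section{Quantum Automorphism Groups and Free Orthogonal Quantum Groups}\label{sec:QAG}

A faithful state $\psi$ on $B$ is a \textit{$\delta$-form} if the multiplication map $B\otimes B\to B$ is $\delta$ times a co-isometry for the GNS inner products. In this case $\delta^2\ge\dim B$. Except in Section \ref{sec:all}, $\G$ is one of the following quantum groups.
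\begin{enumerate}
\item[(A)] $\G=\Gaut(B,\psi)$, where $\psi$ is a $\delta$-form and $\dim B\ge5$. We put $c=2$.
\item[(O)] $\G=O_F^+$, where $F\in\mathrm{GL}(d,\C)$, $F\overline F=\pm1$ and $d\ge3$. We put $\delta=\Tr(F^*F)$ and $c=1$.
\end{enumerate}
In both cases $\delta=q+q^{-1}$ with $0<q<1$. We call every $n\in\N$ \textit{admissible} in case (A), and every even $n$ in case (O). The letter $C$ denotes constants depending only on $\G$, and any further dependence is shown by subscripts.

\subsection{Representation Theory}
We recall the description from \cite{Ba96,Ba02}; see also \cite[Section 3]{Br} and \cite{VaVe}. The irreducible representations $U^n$, $n\in\N$, are self-conjugate, and $U^n$ acts on the range $H_n$ of the Jones--Wenzl projection $p_{cn}$ of the Temperley--Lieb category $\TL(\delta)$. We write $t_n,Q_n,m_n,\varphi_n^\pm$ for the associated objects, so that $m_n=[cn+1]_q$, and we put $\lambda=\|Q_1\|$. The fusion rules are
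\[
U^n\boxtimes U^k\cong\bigoplus_rU^{n+k-2r},\qquad r\in c^{-1}\N,\quad r\le\min\{n,k\}.
\]
The letter $r$ always denotes an element of $c^{-1}\N$. (In case (O) the zig-zag relation of $\TL(\delta)$ carries a sign, which plays no role below.)

Concretely, $H_1=\ker\psi\subset B$ in case (A), and $H_1=\C^d$ in case (O). Define the \textit{contraction} on $H_1\otimes H_1$ to be the multiplication of $B$ in case (A), and $t_1^*$ in case (O). Then $H_n$ is the space of vectors in $H_1^{\otimes n}$ that are killed by contracting any two adjacent factors. In particular $H_{n+k}\subset H_n\otimes H_k$. The operator $Q_n$ is the restriction of $Q_1^{\otimes n}$, and $\#$ is the restriction of $\xi_1\otimes\dots\otimes\xi_n\mapsto\xi_n^\#\otimes\dots\otimes\xi_1^\#$. Since partial traces of Jones--Wenzl projections are scalar,
\begin{equation}\label{eq:marg}
\varphi_n^+(x\otimes1)=\varphi_L^+(x),\qquad\varphi_n^-(1\otimes x)=\varphi_L^-(x)\qquad(x\in\mc B(H_L),\ L\le n),
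\end{equation}
where the arguments on the left are compressed to $H_n$.

\subsection{Explicit Models}
Let $\tau_j\in\TL_{0,2j}(\delta)$ be the isometry obtained by applying $[j+1]_q^{-1/2}(p_j\otimes p_j)$ to $j$ nested cups, so that $t_s=\tau_{cs}$. Put $l=n+k-2r$ and $j=cr$. An isometric intertwiner $H_l\to H_n\otimes H_k$ is given by
\begin{equation}\label{eq:V}
V_r^{n,k}=(\gamma_r^{n,k})^{-1/2}(p_{cn}\otimes p_{ck})(1\otimes\tau_j\otimes1)p_{cl},
\end{equation}
where, by \cite[Section 9.10]{KaLi} (see \cite[Section 3.2]{Br}),
\[
\gamma_r^{n,k}=\frac{1-q^2}{1-q^{2j+2}}\prod_{i=1}^j\frac{(1-q^{2i})(1-q^{2(cl+1+i)})}{(1-q^{2(cn-j+i)})(1-q^{2(ck-j+i)})}.
\]
We also put
\[
\kappa_r^{n,k}=\Big(\frac{m_nm_k}{m_l}\Big)^{1/2}=q^{-cr}\Big(\frac{(1-q^{2cn+2})(1-q^{2ck+2})}{(1-q^2)(1-q^{2cl+2})}\Big)^{1/2}.
\]
Both quantities are symmetric in $n$ and $k$. For an integer $L$ with $r\le L\le n$, the formulas give
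\begin{equation}\label{eq:constants}
C^{-1}\le\gamma_r^{n,k}\le C,\qquad\kappa_r^{n,k}\le Cq^{-cr},\qquad
\Big|\frac{\gamma_r^{n,k}}{\gamma_r^{L,k}}-1\Big|+\Big|\frac{\kappa_r^{n,k}}{\kappa_r^{L,k}}-1\Big|\le Cq^{L-r}.
\end{equation}

For $\xi\in H_n$ and $r\le n$, define $S_r(\xi)$ on $\bigoplus_kH_k$ by $S_r(\xi)\zeta=(V_r^{n,k})^*(\xi\otimes\zeta)$ if $\zeta\in H_k$ with $k\ge r$, and by zero if $k<r$. Then $\sum_rS_r(\xi)^*S_r(\xi)=\|\xi\|^21$. Write $L^2(\G)=\bigoplus_kL_k^2$, where $L_k^2=\overline{H_k}\otimes H_k$. Decomposing $U^n\boxtimes U^k$ shows that
\begin{equation}\label{eq:W}
W(\eta,\xi)=\sum_{r\le n}W_r(\eta,\xi),\qquad W_r(\eta,\xi)|_{L_k^2}=\kappa_r^{n,k}\,\overline{S_r(\eta)}\otimes S_r(\xi):L_k^2\to L^2_{n+k-2r}.
\end{equation}
Schur's lemma, applied to partial traces, gives two further identities:
\begin{align}
\varphi_L^+\big(S_{p/2}(\eta)|_{H_L}\big)&=0&&(\eta\in H_p,\ 1\le p\le L,\ p/2\in c^{-1}\N),\label{eq:left}\\
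(\varphi_L^-\otimes\id)\big(V_{r'}^{L,k'}(V_r^{L,k})^*\big)&=\delta_{k,k'}(\kappa_r^{L,k})^{-2}1&&(k-2r=k'-2r').\label{eq:right}
\end{align}
Indeed, the left side of \eqref{eq:left} is an intertwiner $H_p\to\C$ evaluated at $\eta$. The left side of \eqref{eq:right} is an intertwiner $H_k\to H_{k'}$, and for $k=k'$ its value is found by applying $\varphi_k^-$.

For a unit vector $\xi\in H_n$ and an integer $s\le n$, let $\rho_s\in\mc B(H_s)$ be the reduced density matrix of $\xi$ on the last $s$ factors, and put
\[
N_s(\xi)=\|Q_s^{1/2}\rho_sQ_s^{1/2}\|\le\lambda^s.
\]
The first part of the next lemma is a form of the estimates in the appendix of \cite{VaVe}.

\begin{lem}\label{lem:local}
Let $r\le\min\{n,k\}$, and let $L$ and $s$ be integers.
\begin{enumerate}
\item As maps from $H_n\otimes H_k$ to $H_1^{\otimes(n+k-2r)}$,
\begin{align*}
\|(V_r^{n,k})^*-1^{\otimes(n-L)}\otimes(V_r^{L,k})^*\|&\le Cq^{L-r}\qquad(r\le L\le n),\\
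\|(V_r^{n,k})^*-(V_r^{n,L})^*\otimes1^{\otimes(k-L)}\|&\le Cq^{L-r}\qquad(r\le L\le k).
\end{align*}
\item If $\eta,\xi\in H_n$ are unit vectors and $0\le s\le r$, then
\[
\|S_r(\xi)\|^2\le C\,N_s(\xi)/m_s\qquad\text{and}\qquad\|W_r(\eta,\xi)\|^2\le Cq^{-2c(r-s)}\lambda^sN_s(\xi).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Norms of intertwiners may be computed in $\TL(\delta)$. There, \cite[Lemma A.4]{VaVe} states that
\[
\|(1_x\otimes p_{y+z})(p_{x+y}\otimes1_z)-p_{x+y+z}\|\le Cq^y\qquad(x,y,z\in\N).
\]
The morphism $1\otimes\tau_{cr}^*\otimes1$ maps $H_n\otimes H_k$ into the range of $p_{c(n-r)}\otimes p_{c(k-r)}$. Taking $(x,y,z)=c(n-L,L-r,k-r)$ and using \eqref{eq:V} and \eqref{eq:constants}, we get the first inequality in (1). The second is its mirror image.

On $H_n\otimes H_k$, the morphism $1\otimes\tau_{cr}^*\otimes1$ equals
\[
\Big(\frac{[cs+1]_q[c(r-s)+1]_q}{[cr+1]_q}\Big)^{1/2}(1\otimes\tau_{c(r-s)}^*\otimes1)(1\otimes t_s^*\otimes1),
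\]
and the scalar is at most $(1-q^2)^{-1/2}$. By \eqref{eq:t}, the norm of $\zeta\mapsto(1\otimes t_s^*\otimes1)(\xi\otimes\zeta)$ is at most $m_s^{-1/2}$ times the largest Schmidt coefficient of $(1\otimes Q_s^{1/2})\xi$, and that coefficient is $N_s(\xi)^{1/2}$. This proves the first bound in (2). For the second, apply the first to both factors in \eqref{eq:W}, and use $N_s(\eta)\le\lambda^s$, $m_s\ge q^{-cs}$ and \eqref{eq:constants}.
\end{proof}

We also need a supply of explicit vectors. The proof of the following lemma is postponed to Section \ref{sec:appendix}.

\begin{lem}\label{lem:words}
There are three mutually orthogonal subspaces of $H_1$, called \emph{colours} and permuted by $\#$, and a set $\mc W\subset\bigcup_{n\ge1}H_n$ of unit vectors which is closed under tensor products, with the following properties.
\begin{enumerate}
\item For every admissible $n\ge13$, $\mc W\cap H_n$ contains a neutral vector.
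\item For every $i\ge1$, $\mc W\cap H_{2i+2}$ contains a neutral elementary tensor $z_i$, each factor of which lies in a colour. The sequence of colours obtained by repeating $z_i$ has minimal period $2i+2$.
\item For some $\ell,D\ge1$ and $\mu>0$, $\mc W\cap H_\ell$ contains orthonormal families $(\alpha_i)_{i=1}^D$ and $(\beta_i)_{i=1}^D$ such that $Q_\ell\alpha_i=\mu\alpha_i$, $Q_\ell\beta_i=\mu^{-1}\beta_i$ and $D\mu>\lambda^\ell$.
\end{enumerate}
\end{lem}

Define $0<\theta<1$ by $\theta^{4\ell}=\lambda^\ell/(D\mu)$. Tensor products of the $\alpha_i$ show that $m_{j\ell}\ge(D\mu)^j$, so $\lambda^s/m_s\le C\theta^{4s}$ for all $s$. Lemma \ref{lem:local} therefore gives
\begin{equation}\label{eq:cancel}
\sum_{r>R}\|S_r(\xi)\|^2\le C\theta^R\qquad\text{for every unit vector }\xi\in H_n.
\end{equation}

\section{Approximate Creation Operators}\label{sec:creation}

This section is devoted to the following theorem.

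\begin{thm}\label{thm:creation}
Let $\mc F\subset\mc A$ be finite, $K\ge1$ and $\epsilon>0$. There are $T_1,\dots,T_K\in\mc B(L^2(\G))$ such that, for all $i,i'$,
\begin{enumerate}
\item $T_i+T_i^*\in\mc A_0$;
\item $\|T_{i'}^*aT_i-\delta_{i,i'}h(a)1\|<\epsilon$ and $T_i^*a\Omega=0$ for every $a\in\mc F$;
\item $T_i$ commutes modulo compact operators with right multiplication by any element of $\mc A$.
\end{enumerate}
\end{thm}

For $\eta,\xi\in H_n$, we define the \textit{creation part} of $W(\eta,\xi)$ by
\[
X(\eta,\xi)=\sum_{r<n/2}W_r(\eta,\xi)+\tfrac12W_{n/2}(\eta,\xi).
\]
We only use this for admissible $n$, so that $n/2\in c^{-1}\N$. If $\eta$ and $\xi$ are neutral, comparing degrees in \eqref{eq:adjoint} gives $W_r(\eta,\xi)^*=W_{n-r}(\eta^\#,\xi^\#)$. Hence
\begin{equation}\label{eq:split}
W(\eta,\xi)=X(\eta,\xi)+X(\eta^\#,\xi^\#)^*.
\end{equation}

\begin{defn}
Let $\xi\in H_n$ and $\xi'\in H_{n'}$, where $n,n'\ge2L$.
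\begin{enumerate}
\item The \textit{end marginal} of $\xi$ is the positive functional $\omega_\xi^L$ on $\mc B(H_L\otimes H_L)$ given by $\omega_\xi^L(x\otimes y)=\langle\xi|(x\otimes1\otimes y)\xi\rangle$. We use the same notation for any vector in $H_L\otimes H_1^{\otimes(n-2L)}\otimes H_L$.
\item For $j\in\Z$, the pair $(\xi,\xi')$ is \textit{$(L,j)$-separated} if there are distinct colours $E,E'$ and a position $i$, with $L<i\le n-L$ and $L<i+j\le n'-L$, such that
\[
\xi\in H_1^{\otimes(i-1)}\otimes E\otimes H_1^{\otimes(n-i)},\qquad\xi'\in H_1^{\otimes(i+j-1)}\otimes E'\otimes H_1^{\otimes(n'-i-j)}.
\]
\end{enumerate}
\end{defn}

We write $\xi^+=\xi$ and $\xi^-=\xi^\#$.

\subsection{The Choice of $\xi$}

\begin{lem}\label{lem:xi}
Let $I$ be a finite set and $L\ge1$. There are $n_0\ge2L$ and neutral unit vectors $\xi_{\iota,n}\in H_n$, defined for $\iota\in I$ and all admissible $n\ge n_0$, with the following properties.
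\begin{enumerate}
\item Each $\xi=\xi_{\iota,n}^\pm$ satisfies
\begin{equation}\label{eq:decay}
\|W_r(\eta,\xi)\|\le C\theta^r\|\eta\|\qquad(\eta\in H_n,\ r\le n/2),
\end{equation}
where $C$ does not depend on $I$, $L$ or $n$.
\item For each sign, the end marginal $\omega^L_{\xi_{\iota,n}^\pm}$ does not depend on $\iota$ or $n$.
\item For $|j|\le L$ and signs $\sigma,\sigma'$, the pair $(\xi_{\iota,n}^\sigma,\xi_{\iota',n'}^{\sigma'})$ is $(L,j)$-separated, unless $\iota=\iota'$, $\sigma=\sigma'$ and $j=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $2|I|$ distinct tensors $z_i$ from Lemma \ref{lem:words}, all of length greater than $L$, and let $P$ be the largest of their lengths. Replace each by a tensor power of length at least $L+P^2$. Label the resulting tensors $v_\iota,v_\iota'$ $(\iota\in I)$, and let $\Lambda$ bound their lengths. Put
\[
\mc N(\zeta)=D^{-1/2}\sum_{i=1}^D\alpha_i\otimes\zeta\otimes\beta_i,\qquad
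\xi_{\iota,n}=\mc N^M\big(v_\iota\otimes\mc N^{M'}(\zeta)\otimes v_\iota'\big).
\]
Here $M\ge L$ is an integer depending only on $L$ and $\Lambda$, to be fixed below. The integer $M'\ge0$ and the neutral vector $\zeta\in\mc W$, of length in $[13,13+2\ell)$, are chosen so that the total length is $n$. This is possible for all large admissible $n$. The vector $\xi_{\iota,n}$ is a combination of elements of $\mc W$, so it lies in $H_n$. It is a neutral unit vector, and (2) holds because $\mc N^M$ is an isometry which adds at least $L$ factors at each end.

The vector $\xi_{\iota,n}^+$ has $v_\iota$ as a tensor factor starting at position $M\ell+1$, and $\xi_{\iota,n}^-$ has $(v_\iota')^\#$ there. After a shift by $j$, any two of these tensors overlap in at least $P^2$ positions. If their colours agree throughout the overlap, then the corresponding periodic sequences agree everywhere. They then have the same minimal period, so $(\iota,\sigma)=(\iota',\sigma')$. This period divides $j$ and exceeds $L$, so $j=0$. This proves (3).

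Let $\xi=\xi_{\iota,n}$, and let $|v_\iota'|$ be the length of $v_\iota'$. Consider the integers
\[
s=i\ell\quad(0\le i\le M)\qquad\text{and}\qquad s=i\ell+|v_\iota'|\quad(M\le i\le M+M').
\]
Since the $\alpha$'s are orthonormal, $\rho_s$ is the uniform mixture of $D^i$ orthonormal eigenvectors of $Q_s$, each with eigenvalue $\mu^{-i}$. Thus $N_s(\xi)=(D\mu)^{-i}$, that is,
\[
\lambda^sN_s(\xi)=\lambda^{s-i\ell}\theta^{4i\ell}.
\]
If $r\le M\ell$, there is such an $s=i\ell\le r$ with $r-s<\ell$, and Lemma \ref{lem:local}(2) gives $\|W_r(\eta,\xi)\|^2\le C\theta^{4r}$ for every unit vector $\eta$. If $M\ell<r\le n/2$, there is such an $s\le r$ with $r-s\le2\Lambda+2\ell+13$, and we get
\[
\|W_r(\eta,\xi)\|^2\le C_\Lambda\theta^{4r}\le C_\Lambda\theta^{2M\ell}\theta^{2r}.
\]
The same bounds hold for $\xi^\#$, because the $\alpha_i^\#$ have eigenvalue $\mu^{-1}$ and the $\beta_i^\#$ are orthonormal. Taking $M$ with $C_\Lambda\theta^{2M\ell}\le1$ proves (1).
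\end{proof}

\subsection{The Choice of $\eta$}

\begin{lem}\label{lem:eta}
Let $L\ge1$ and put $d_L^*=(\dim H_L)^4$. For every $\epsilon>0$ and $n_0\ge2L$, there are admissible $n_\nu\ge n_0$, neutral unit vectors $\eta_\nu\in H_{n_\nu}$ and weights $\pi_\nu\ge0$ with sum $1$, indexed by $1\le\nu\le d_L^*$, such that for both signs
\[
\Big\|\sum_\nu\pi_\nu\,\omega^L_{\eta_\nu^\pm}-\varphi_L^+\otimes\varphi_L^-\Big\|<\epsilon.
\]
\end{lem}

\begin{proof}
We first show that fusion nearly preserves end marginals. Let $R\le L'$, and let $\zeta\in H_n$ and $\zeta'\in H_k$ be unit vectors with $n,k\ge L+L'$. Put
\[
y_r=\big(1^{\otimes(n-L')}\otimes(V_r^{L',L'})^*\otimes1^{\otimes(k-L')}\big)(\zeta\otimes\zeta')\qquad(r\le L').
\]
These maps do not touch the first or last $L$ factors, and $\sum_rV_r^{L',L'}(V_r^{L',L'})^*=1$. Hence $\sum_r\omega_{y_r}^L=\omega^L_{\zeta\otimes\zeta'}$. For $r\le R$, two applications of Lemma \ref{lem:local}(1) give $\|y_r-S_r(\zeta)\zeta'\|\le C_Rq^{L'}$. Together with \eqref{eq:cancel}, this implies $\sum_{r>R}\|y_r\|^2\le C\theta^R+C_Rq^{L'}$, and therefore
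\begin{equation}\label{eq:fusion}
\Big\|\sum_{r\le R}\omega^L_{S_r(\zeta)\zeta'}-\omega^L_{\zeta\otimes\zeta'}\Big\|\le C\theta^R+C_Rq^{L'}.
\end{equation}
Given $\epsilon'>0$, fix $R$ and then $L'$ so that the right side is less than $\epsilon'$.

Take $n$ large, and an orthonormal basis $(e_i)$ of $H_n$ with $Q_ne_i=\lambda_ie_i$. Let $\mc Z$ be the finite family of vectors
\[
(\lambda_i/m_n)^{1/2}S_r(e_i)e_i^\#\qquad(r\le R).
\]
They are neutral, because $e_i\otimes e_i^\#$ is, and their squared norms add up to at most $1$. By \eqref{eq:fusion} and \eqref{eq:marg}, the restrictions of $\sum_{\zeta\in\mc Z}\omega_\zeta^L$ to the first and second copy of $\mc B(H_L)$ are within $\epsilon'$ of $\varphi_L^+$ and $\varphi_L^-$, respectively. The tensor product of these two restrictions is $\sum_{\zeta,\zeta'\in\mc Z}\omega^L_{\zeta\otimes\zeta'}$. A second application of \eqref{eq:fusion} gives
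\[
\Big\|\sum_{\zeta,\zeta'\in\mc Z}\sum_{r\le R}\omega^L_{S_r(\zeta)\zeta'}-\varphi_L^+\otimes\varphi_L^-\Big\|\le3\epsilon'.
\]
The vectors $S_r(\zeta)\zeta'$ are neutral, and their lengths are admissible and at least $4n-6R$. After normalization, we have a convex combination of end marginals of unit vectors within $6\epsilon'$ of $\varphi_L^+\otimes\varphi_L^-$. The state space of $\mc B(H_L\otimes H_L)$ has dimension $d_L^*-1$, so Carath\'eodory's theorem reduces the number of terms to $d_L^*$. Finally, $\#$ interchanges the two ends and also interchanges $\varphi_L^+$ and $\varphi_L^-$, so the same estimate holds for the vectors $\eta_\nu^\#$.
\end{proof}

\subsection{The Main Estimate}

\begin{lem}\label{lem:main}
Let $a=W(\eta_0,\xi_0)$ for unit vectors $\eta_0,\xi_0\in H_p$, with $a=1$ if $p=0$. Let $L>p+R$ and $n,n'\ge2L$. Let $\eta,\xi\in H_n$ and $\eta',\xi'\in H_{n'}$ be unit vectors, where $\xi$ and $\xi'$ satisfy \eqref{eq:decay}.
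\begin{enumerate}
\item If $(\xi,\xi')$ is $(L,j)$-separated for all $|j|\le p$, then
\[
\|X(\eta',\xi')^*aX(\eta,\xi)\|\le C_a\theta^R+C_{a,R}\,q^L.
\]
\item If $(\xi,\xi)$ is $(L,j)$-separated for all $0<|j|\le p$, then
\[
\|X(\eta,\xi)^*aX(\eta,\xi)-\Theta(\omega_\eta^L,\omega_\xi^L)\|\le C_a\theta^R+C_{a,R}\,q^L.
\]
Here $\Theta$ is a real-bilinear map of norm at most $C_{a,R}$, depending only on $a,R,L$, such that
\begin{equation}\label{eq:Theta}
\|\Theta(\varphi_L^+\otimes\varphi_L^-,\omega)-h(a)1\|\le C\theta^R\qquad\text{for every state }\omega.
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq:decay}, replacing each $X$ by $\sum_{r\le R}W_r$ introduces an error of at most $C_a\theta^R$. We are left with at most $C_{a,R}$ terms
\[
W_{r'}(\eta',\xi')^*\,W_{r_0}(\eta_0,\xi_0)\,W_r(\eta,\xi)\qquad(r,r'\le R,\ r_0\le p).
\]
Fix one of them and put $j=p-2r_0$. It maps $L_k^2$ to $L_{k'}^2$, where
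\[
l=n+k-2r\qquad\text{and}\qquad l+j=n'+k'-2r'.
\]
Since $k'-k$ is constant, it suffices to estimate these blocks uniformly in $k$. By \eqref{eq:W}, the block is
\begin{equation}\label{eq:block}
\kappa_{r'}^{n',k'}\kappa_{r_0}^{p,l}\kappa_r^{n,k}\ \overline{S_{r'}(\eta')^*S_{r_0}(\eta_0)S_r(\eta)}\otimes S_{r'}(\xi')^*S_{r_0}(\xi_0)S_r(\xi).
\end{equation}
The scalar is at most $C_{a,R}$, and both tensor factors are contractions.

Define a contraction $Z_r(\xi):H_k\to H_{n-L}\otimes H_{L+k-2r}\subset H_1^{\otimes l}$ by
\[
Z_r(\xi)\zeta=\big(1^{\otimes(n-L)}\otimes(V_r^{L,k})^*\big)(\xi\otimes\zeta),
\]
and let $x(\xi_0):H_L\to H_{L+j}$ be the restriction of $S_{r_0}(\xi_0)$. Lemma \ref{lem:local}(1), applied to each of the three factors, gives
\begin{equation}\label{eq:leg}
\big\|S_{r'}(\xi')^*S_{r_0}(\xi_0)S_r(\xi)|_{H_k}-Z_{r'}(\xi')^*(x(\xi_0)\otimes1)Z_r(\xi)\big\|\le C_{a,R}\,q^L.
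\end{equation}
The same holds for the $\eta$'s.

Suppose that $(\xi,\xi')$ is $(L,j)$-separated, at position $i$ and with colours $E,E'$. The map $Z_r(\xi)$ leaves the first $n-L$ factors of $\xi$ alone, and $x(\xi_0)\otimes1$ replaces the first $L$ factors by $L+j$ factors. So the range of $(x(\xi_0)\otimes1)Z_r(\xi)$ has colour $E$ at position $i+j$, while the range of $Z_{r'}(\xi')$ has colour $E'$ there. The second operator in \eqref{eq:leg} is therefore zero. This proves (1), and it disposes of the terms with $j\ne0$ in (2).

Now let $j=0$ and $(\eta',\xi')=(\eta,\xi)$. Then $r_0=p/2$, $k-2r=k'-2r'$, $\kappa_{r_0}^{p,l}=m_p^{1/2}$, and
\[
Z_{r'}(\xi)^*(x(\xi_0)\otimes1)Z_r(\xi)=(\omega_\xi^L\otimes\id)(x(\xi_0)\otimes Y),\qquad Y=V_{r'}^{L,k'}(V_r^{L,k})^*.
\]
Let $\Theta(\omega',\omega)$ be the sum over $r,r'\le R$ of the operators with blocks
\[
m_p^{1/2}\kappa_{r'}^{L,k'}\kappa_r^{L,k}\ \overline{(\omega'\otimes\id)(x(\eta_0)\otimes Y)}\otimes(\omega\otimes\id)(x(\xi_0)\otimes Y):L_k^2\to L_{k'}^2\qquad(k\ge r).
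\]
If $p/2\notin c^{-1}\N$, there are no terms with $j=0$ and we put $\Theta=0$. The inequality in (2) and the bound on $\|\Theta\|$ follow from \eqref{eq:constants}, \eqref{eq:block} and \eqref{eq:leg}.

It remains to take $\omega'=\varphi_L^+\otimes\varphi_L^-$. If $p\ge1$, then $\Theta(\omega',\omega)=0=h(a)1$ by \eqref{eq:left}. If $a=1$, then by \eqref{eq:right} the operator $\Theta(\omega',\omega)$ is block diagonal, with blocks
\[
1\otimes\sum_{r\le\min\{R,k\}}(\omega\otimes\id)\big(1\otimes V_r^{L,k}(V_r^{L,k})^*\big).
\]
This is a convex combination of operators $1\otimes\sum_{r\le R}S_r(\zeta)^*S_r(\zeta)|_{H_k}$ with $\zeta\in H_L$ a unit vector. By \eqref{eq:cancel}, it is within $C\theta^R$ of $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:creation}]
By linearity, we may assume that $\mc F$ consists of elements $a$ as in Lemma \ref{lem:main}, of degree at most $p$. Let $\mc E(R,L)=C_{\mc F}\theta^R+C_{\mc F,R}\,q^L$ bound all the errors in that lemma, including the one in \eqref{eq:Theta}. We make the following choices, in order.
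\begin{itemize}
\item Choose $R$, and then $L>p+R$, with $\mc E(R,L)<\epsilon/4$.
\item Choose $R_1$, and then $L_1>\max\{L,p+R_1\}$, with $2d_L^*\,\mc E(R_1,L_1)<\epsilon/4$.
\item Apply Lemma \ref{lem:xi} to $L_1$ and $I=\{1,\dots,K\}\times\{1,\dots,d_L^*\}$. This gives $n_0$ and vectors $\xi_{(i,\nu),n}$.
\item Apply Lemma \ref{lem:eta} to $L$ and $n_0$, with an error whose product with $\|\Theta\|$ is less than $\epsilon/4$ for every $a\in\mc F$. Here $\Theta$ is the map associated with $a,R,L$.
\end{itemize}
Put $\xi_{i,\nu}=\xi_{(i,\nu),n_\nu}$ and define
\[
T_i=\sum_\nu\sum_{\sigma=\pm}(\pi_\nu/2)^{1/2}X(\eta_\nu^\sigma,\xi_{i,\nu}^\sigma).
\]
By \eqref{eq:split}, $T_i+T_i^*$ is the same sum with $W$ in place of $X$. So (1) follows from \eqref{eq:adjoint}.

Expand $T_{i'}^*aT_i$. The coefficients add up to at most $2d_L^*$, by the Cauchy--Schwarz inequality. By Lemma \ref{lem:main}(1) with parameters $(R_1,L_1)$, the terms with $(i,\nu,\sigma)\ne(i',\nu',\sigma')$ therefore contribute less than $\epsilon/4$ in total. If $i\ne i'$, these are all the terms. If $i=i'$, apply Lemma \ref{lem:main}(2) with parameters $(R,L)$ to the others. The end marginal $\omega^\sigma=\omega^L_{\xi_{i,\nu}^\sigma}$ does not depend on $\nu$, so their sum is within $\epsilon/4$ of
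\[
\frac12\sum_{\sigma=\pm}\Theta\Big(\sum_\nu\pi_\nu\,\omega^L_{\eta_\nu^\sigma},\ \omega^\sigma\Big).
\]
By our last choice and \eqref{eq:Theta}, this is within $\epsilon/2$ of $h(a)1$. Moreover, the range of $T_i$ lies in $\bigoplus_{l\ge n_0/2}L_l^2$ and $n_0/2>p$, so $T_i^*a\Omega=0$. This proves (2).

For (3), note that $T_i$ is a finite combination of operators $W_r(\eta,\xi)$. Right multiplication by an element of $\mc A$ is a finite combination of their mirror images, built from maps $\zeta\mapsto(V_{r'}^{k,n'})^*(\zeta\otimes\xi')$. Take one operator of each kind, and let $L$ now be an arbitrary large integer. By Lemma \ref{lem:local}(1) and \eqref{eq:constants}, on $L_k^2\subset\overline{H_1^{\otimes k}}\otimes H_1^{\otimes k}$ with $k$ large, the first operator is within $O(q^L)$ of a fixed operator acting on the first $L$ factors of each side. The second is within $O(q^L)$ of one acting on the last $L$ factors. These approximations commute and are bounded independently of $L$. So the norm of the commutator on $L_k^2$ tends to $0$ as $k\to\infty$. The commutator shifts degrees by a constant and each $L_k^2$ is finite dimensional, so it is compact.
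\end{proof}

\section{Algebraic Structure}\label{sec:structure}

\subsection{Factoriality and Fullness}
Let $\Gamma$ be the subgroup of $\R_+^*$ generated by the eigenvalues of $Q_1\otimes Q_1$. In case (A), it is generated by the ratios of eigenvalues of the density of $\psi$ within each matrix block of $B$ (see Section \ref{sec:appendix}). We write $\|x\|_2=\|x\Omega\|$.

\begin{thm}\label{thm:factor}
Let $\G=\Gaut(B,\psi)$ with $\psi$ a $\delta$-form and $\dim B\ge5$, or let $\G=O_F^+$ with $F$ of size at least $3$. There is a finite set $\mc S\subset\mc A_0$ such that
\begin{equation}\label{eq:gap}
\|x-h(x)1\|_2^2\le C\sum_{w\in\mc S}\|wx-xw\|_2^2\qquad(x\in L^\infty(\G)).
\end{equation}
Consequently $L^\infty(\G)$ is a full factor, and the centralizer of $h$ has trivial relative commutant. Its $\mathrm{Sd}$-invariant is $\Gamma$. It is of type II$_1$ if $\Gamma=\{1\}$, of type III$_t$ if $\Gamma=t^\Z$ with $0<t<1$, and of type III$_1$ otherwise.
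\end{thm}

\begin{rem}
For the tracial $\delta$-form, $L^\infty(\G)$ is solid by \cite{Br}. A full II$_1$-factor is not injective, so $L^\infty(\G)$ is prime whenever $\dim B\ge5$.
\end{rem}

Fix $K$ and a finite set $\mc F\ni1$. Let $T_1,\dots,T_K$ be given by Theorem \ref{thm:creation}, and put $w_i=T_i+T_i^*$. Below, $o(1)$ refers to $\epsilon\to0$. The row with entries $T_i$ has norm $1+o(1)$, and the column with entries $T_i$ has norm $\sqrt K+o(1)$. Expanding $w_iaw_i$ into four terms therefore gives
\begin{equation}\label{eq:average}
\Big\|\sum_{i=1}^Kw_iaw_i-Kh(a)1\Big\|\le(2\sqrt K+1)\|a\|+o(1)\qquad(a\in\mc F).
\end{equation}

\begin{lem}\label{lem:average}
There is a sequence of maps of the form $\Phi_n(a)=K^{-1}\sum_{i=1}^Kw_iaw_i$, with $K$ and $w_i=w_i^*\in\mc A_0$ depending on $n$, such that $\|\Phi_n(a)-h(a)1\|\to0$ for all $a\in C_r(\G)$. In particular, if $\omega\in C_r(\G)^*$ satisfies $\omega(wa)=\omega(aw)$ for all $w\in\mc A_0$ and $a\in C_r(\G)$, then $\omega=\omega(1)h$.
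\end{lem}

\begin{proof}
Inequality \eqref{eq:average} gives a sequence converging on a basis of $\mc A$. Since $\|\Phi_n\|=\|\Phi_n(1)\|\to1$, it converges on all of $C_r(\G)$. For the last claim, pass to the limit in $\omega(\Phi_n(a))=\omega(\Phi_n(1)a)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:factor}]
For self-adjoint $w\in\mc A_0$, right multiplication by $w$ is the self-adjoint operator $w'=JwJ$. For a finite family $\mc S$ of such elements, put $\mc D_{\mc S}=\sum_{w\in\mc S}(w-w')^2$.

First take $\mc S=(w_1,\dots,w_K)$ as above, with $K=25$. By \eqref{eq:average}, both $\sum_iw_i^2$ and $\sum_i(w_i')^2$ lie between $14-o(1)$ and $36+o(1)$. Hence $\|\sum_iT_iw_i'\|\le6+o(1)$. By Theorem \ref{thm:creation}(3),
\[
\sum_iw_iw_i'=\sum_iT_iw_i'+\Big(\sum_iT_iw_i'\Big)^*\quad\text{modulo compact operators}.
\]
It follows that $\mc D_{\mc S}\ge28-24-o(1)$ in the Calkin algebra. For small $\epsilon$, the essential spectrum of $\mc D_{\mc S}$ is thus contained in $[3,\infty)$, and this remains true when $\mc S$ is enlarged.

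Suppose that $\zeta$ is killed by $w-w'$ for every self-adjoint $w\in\mc A_0$. Then Lemma \ref{lem:average} applies to the functional $a\mapsto\langle\zeta|a\Omega\rangle$, and so $\zeta\in\C\Omega$. Since $\ker\mc D_{\mc S}$ is finite dimensional, adding finitely many elements to $\mc S$ makes $\ker\mc D_{\mc S}=\C\Omega$. Then $\mc D_{\mc S}$ is bounded below on $\Omega^\perp$, which is \eqref{eq:gap}.

By \eqref{eq:gap}, only scalars in $L^\infty(\G)$ commute with $\mc A_0$. So $L^\infty(\G)$ is a factor, and the centralizer of $h$ is an irreducible subfactor. Applying \eqref{eq:gap} to $x_n$ and $x_n^*$ shows that every bounded central sequence $(x_n)$ is trivial, so $L^\infty(\G)$ is full.

Finally, the modular operator of $h$ is diagonalizable, and its eigenvalues on $L_n^2$ are those of $Q_n\otimes Q_n$. So its point spectrum generates $\Gamma$. For an almost periodic state whose centralizer is a factor, the $S$-invariant is the spectrum of the modular operator \cite{Co73}. If the algebra is also full, then the point spectrum is a group and equals the $\mathrm{Sd}$-invariant \cite[Section 4]{Co74}. This gives the remaining assertions.
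\end{proof}

\subsection{Simplicity and Selflessness of $C_r(\G)$}

\begin{thm}\label{thm:simple}
Let $\G$ be as in Theorem \ref{thm:factor}. Then $C_r(\G)$ is simple. Any state on it which is tracial, or KMS for the modular group of $h$, is equal to $h$. Moreover, $(C_r(\G),h)$ is selfless.
\end{thm}

\begin{proof}
Put $A=C_r(\G)$. The maps $\Phi_n$ of Lemma \ref{lem:average} preserve ideals. So a closed ideal containing a non-zero $a\ge0$ contains $h(a)1$, which is non-zero because $h$ is faithful. Tracial states and KMS states satisfy the hypothesis on $\omega$ in the same lemma, and therefore equal $h$.

For selflessness we use Ozawa's argument \cite{Oz}. Apply Theorem \ref{thm:creation} with $K=1$, with $\epsilon\to0$, and with finite sets containing $1$ and increasing to a basis of $\mc A$. The resulting sequence defines $T\in\mc B(L^2(\G))^{\mc U}$, for a free ultrafilter $\mc U$ on $\N$, with
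\[
T^*aT=h(a)1\quad(a\in A),\qquad T+T^*\in A^{\mc U}.
\]
Let $(\mc T,\omega_0)$ be the Toeplitz algebra with its vacuum state, and let $v$ be its generating isometry. The free product $(A,h)*(\mc T,\omega_0)$ is a Toeplitz--Pimsner algebra. It is the universal C$^\ast$-algebra generated by $A$ and an element $v$ with $v^*av=h(a)1$ for $a\in A$; see \cite[Section 4.6]{BrOz} and \cite{Oz}. So there is a $\ast$-homomorphism $\pi$ on it which is the diagonal embedding on $A$ and sends $v$ to $T$.

Let $\omega$ be the limit along $\mc U$ of the vector states given by $\Omega$. By Theorem \ref{thm:creation}(2), $\omega$ vanishes on every product which ends with $T^*a$ or begins with $aT$, where $a\in A$. The free product state has the same property with respect to $v$. Every word in $A$, $v$ and $v^*$ reduces either to such a product or to an element of $A$. Hence $\omega\circ\pi$ is the free product state.

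Thus $\pi$ restricts to a state-preserving $\ast$-homomorphism
\[
(A,h)*\big(C^*(1,v+v^*),\omega_0\big)\to(A^{\mc U},h^{\mc U}).
\]
The state on the left is a free product of faithful states, so it is faithful, and this map is injective.
\end{proof}

By \cite[Theorem 3.1]{Ro}, we obtain the following.

\begin{cor}\label{cor:regular}
Let $\G$ be as in Theorem \ref{thm:factor}. If $\G$ is of Kac type, then $C_r(\G)$ has stable rank one and strict comparison with respect to its unique trace. This applies to $S_n^+$ for $n\ge5$ and to $O_n^+$ for $n\ge3$. If $\G$ is not of Kac type, then $C_r(\G)$ is purely infinite.
\end{cor}

\subsection{Arbitrary Faithful States}\label{sec:all}
Now let $\psi$ be any faithful state on $B$, and let $\G=\Gaut(B,\psi)$. Let $B=\bigoplus_iB_i$ be the coarsest direct sum decomposition in which each normalized restriction $\psi_i$ is a $\delta_i$-form. By \cite[Section 4.3]{DeFrYa}, the dual of $\G$ is the free product of the duals of the quantum groups $\G_i=\Gaut(B_i,\psi_i)$. So $C_r(\G)$ and $L^\infty(\G)$ are the corresponding free products with respect to the Haar states \cite{Wa95}. Summands $B_i=\C$ contribute nothing, and we discard them. Call $(B,\psi)$ \textit{exceptional} if what remains is at most one summand, of dimension at most $4$, or exactly two summands, both equal to $\C^2$.

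\begin{thm}\label{thm:all}
Let $\psi$ be a faithful state on a finite dimensional C$^\ast$-algebra $B$, and assume that $\G=\Gaut(B,\psi)$ is not the trivial group. The following are equivalent.
\begin{enumerate}
\item $(B,\psi)$ is not exceptional.
\item $\G$ is not co-amenable.
\item $L^\infty(\G)$ is a factor.
\item $L^\infty(\G)$ is a full factor.
\item $C_r(\G)$ is simple.
\item $(C_r(\G),h)$ is selfless.
\end{enumerate}
\end{thm}

\begin{proof}
In the exceptional cases, $\G$ is $S_2$, $S_3$, $S_4^+$, the dual of $\Z_2*\Z_2$, or, by \cite{So}, $SO_q(3)$ with $0<q\le1$. All of these are co-amenable, so the counit is a character of $C_r(\G)$, and (2), (5) and (6) fail. None of their von Neumann algebras is a factor. This is clear for the classical groups and for $\Z_2*\Z_2$, and for $S_4^+$ see \cite[Section 5.1]{Br}. For $q<1$, let $\gamma$ be the normal generator of $C(SU_q(2))$. Its phase is a central Haar unitary in $L^\infty(SU_q(2))$, and the square of this phase lies in $L^\infty(SO_q(3))$.

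It remains to show that (1) implies (4) and (6), since these imply the other conditions. If there is one summand, we apply Theorems \ref{thm:factor} and \ref{thm:simple}. Suppose that there are at least two. We claim that $C_r(\G_i)$ contains a group of unitaries which centralize the Haar state and are mutually orthogonal in $L^2(\G_i)$, of order $2$ if $B_i=\C^2$ and of order at least $3$ otherwise.
\begin{itemize}
\item If $B_i=\C^n$, a row of the magic unitary generates $\C^n$ with the uniform measure. This gives a copy of $\Z_n$.
\item If $B_i=M_2(\C)$, then $\mathrm{Re}\,\gamma^2$ lies in the centralizer. Its distribution has no atoms, since that of $\gamma$ is rotation invariant with no atom at $0$. So a continuous function of it is a Haar unitary.
\item If $\dim B_i\ge5$, the weak closure of $\mc A_0$ is an irreducible finite subfactor of $L^\infty(\G_i)$ by Theorem \ref{thm:factor}, hence a II$_1$-factor. A unital C$^\ast$-algebra with a diffuse trace contains a Haar unitary \cite{Th}, and this applies to the norm closure of $\mc A_0$.
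\end{itemize}
Since $(B,\psi)$ is not exceptional, we can now write $C_r(\G)$ as a free product of two algebras which contain such groups, of orders at least $2$ and at least $3$ respectively. In this situation the von Neumann algebra free product is a full factor \cite[Theorem 11]{Bar}. Also Avitzour's condition \cite{Av} holds, so the C$^\ast$-algebra free product is selfless \cite[Theorem A]{FKOP}.
\end{proof}

\section{Appendix -- Proof of Lemma \ref{lem:words}}\label{sec:appendix}

\begin{proof}[Proof of Lemma \ref{lem:words}]
In each case we list some tensors, called syllables, and let $\mc W$ consist of their normalized tensor products. To see that $\mc W\subset\bigcup_nH_n$, it is enough to check that adjacent factors have zero contraction. In case (A), $t_1^*$ is a positive multiple of $b\otimes b'\mapsto\psi(bb')$, so \eqref{eq:t} gives $(Q_1^{1/2}b)^\#=b^*$. That is, $Q_1$ and $\#$ are the restrictions to $\ker\psi$ of the modular operator and the modular conjugation of $\psi$.

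\medskip
\textit{Case (A), $B$ commutative.} Here $\psi$ is uniform and $Q_1=1$. Let $\chi_1,\dots,\chi_5$ be five distinct minimal projections. Put $a=\chi_1-\chi_2$, and let $b,b'$ be orthogonal non-zero real functions of mean zero supported on $\{3,4,5\}$. The colours are $\C a$, $\C b$ and $\C b'$. The syllables are
\[
a\otimes b,\qquad a\otimes b',\qquad a\otimes(\chi_3-\chi_4)\otimes(\chi_1-\chi_5)\otimes(\chi_2-\chi_3)\otimes(\chi_4-\chi_5).
\]
In any product of syllables, adjacent factors have disjoint supports. Part (1) is clear. For (2), normalize $(a\otimes b)^{\otimes i}\otimes a\otimes b'$. For (3), take $\ell=D=2$ and $\mu=1$, and let $\alpha_1=\beta_1$ and $\alpha_2=\beta_2$ be the first two syllables, normalized.

\medskip
\textit{The remaining cases.} We find non-zero eigenvectors $e,f,x,y$ of $Q_1$ with the following properties.
\begin{itemize}
\item $Q_1e=\lambda e$, $f\in\C e^\#$ and $e\perp f$.
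\item $x$ and $y$ are orthogonal to $e$ and $f$, and have mutually inverse eigenvalues.
\item The tensors $e\otimes e$, $e\otimes x$, $x\otimes f$, $f\otimes f$, $f\otimes y$ and $y\otimes e$ have zero contraction.
\end{itemize}

In case (A), choose matrix units $e_{ij}$ of $B$ which diagonalize the density of $\psi$, and put $\psi_i=\psi(e_{ii})$. Then $Q_1e_{ij}=(\psi_i/\psi_j)e_{ij}$ for $i\ne j$, and $Q_1$ fixes the diagonal elements of $\ker\psi$. Label the units so that $e_{12}$ has eigenvalue $\lambda$. As $B\ne M_2(\C)$, there is a third diagonal unit $e_{00}$, possibly in another block. Take
\[
e=e_{12},\qquad f=e_{21},\qquad x=\psi_1^{-1}e_{11}-\psi_0^{-1}e_{00},\qquad y=\psi_2^{-1}e_{22}-\psi_0^{-1}e_{00}.
\]

In case (O), eigenvectors $\xi,\zeta$ have zero contraction exactly when $\zeta\perp\xi^\#$, and $\xi^{\#\#}=\pm\xi$. Choose $e$ with $Q_1e=\lambda e$ and $e\perp e^\#$. The orthogonality is automatic if $\lambda>1$ or if the sign is negative. Otherwise take $e=e_1+ie_2$, with $e_1,e_2$ orthonormal and fixed by $\#$. Put $f=e^\#$. Since $d\ge3$, there is an eigenvector $x$ orthogonal to $e$ and $f$, and we put $y=x^\#$.

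In both cases the colours are $\C e$, $\C f$ and $\{e,f\}^\perp$. We use the syllables
\[
s_{i,j}=y\otimes e^{\otimes i}\otimes x\otimes f^{\otimes j}\qquad(i,j\ge1),
\]
which have eigenvalue $\lambda^{i-j}$. Normalizing $s_{i,i}$ gives $z_i$. This proves (2), and also (1) for even $n$. For (3), fix an integer $D>\lambda^8$, and let $\alpha_i$ and $\beta_i$ be the normalizations of
\[
s_{i,1}\otimes s_{D+1-i,1}\qquad\text{and}\qquad s_{1,i}\otimes s_{1,D+1-i}\qquad(1\le i\le D).
\]
Distinct members of either family have different colours at some position, so they are orthogonal. We have $\ell=D+7$ and $\mu=\lambda^{D-1}$, and hence $D\mu>\lambda^\ell$.

It remains to treat odd $n$ in case (A). Put
\[
g=\psi_1\,x\otimes e-\psi_2\,e\otimes y\ne0.
\]
Since $xe=\psi_1^{-1}e$ and $ey=\psi_2^{-1}e$, the contraction of $g$ is zero. As also $ex=e^2=ye=0$, we have $e\otimes g\otimes e\in H_4$. So we may add the syllable
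\[
y\otimes e\otimes g\otimes e\otimes x\otimes f^{\otimes3},
\]
which is neutral and has length $9$. Its products with the $z_i$ give every odd length $n\ge13$.
\end{proof}

\end{document}
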